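# Torsors over punctured surfaces and Steinberg symbols

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over a field $k$ of characteristic $p>0$, we determine the smooth $k$-group schemes whose torsors extend across the closed points of all geometrically regular surfaces. Extension was known for pseudo-reductive groups, and for quasi-reductive groups at points that lie on a smooth curve. We show that it fails for some quasi-reductive groups as soon as $[k:k^p]>p$, and that the failure is governed by $K_2$: the only obstruction is an algebraic Steinberg symbol with values in the unipotent radical. For commutative, $p$-torsion, wound groups, these symbols classify the torsors over a punctured Henselian surface.

The same symbols describe the simply connected, perfect, quasi-reductive groups. For $p\ge5$, we classify these groups in terms of a finite-dimensional algebraic version of $K_2$, and we deduce that their torsors always extend if and only if they are pseudo-reductive.

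## 1. The extension problem for torsors

### 1.1. The main result

In 1979, Colliot-Thélène and Sansuc [CTS79, §6] deduced from the Auslander–Buchsbaum formula that torsors under a reductive group extend uniquely across the closed points of a regular scheme of dimension $2$. Bouthier, Česnavičius, and Scavia [BČS25] found that this persists far beyond reductive groups over imperfect fields, and made it the basis of their solution of the Grothendieck–Serre question for smooth groups. Their extension theorem restricts either the group or the point. We solve the extension problem for all smooth groups.

For a smooth $k$-group scheme $G$, let $G^{\mathrm{sm,lin}}$ be its largest connected, smooth, affine $k$-subgroup, and let $\mathscr R_u(G)$ be its largest connected, smooth, unipotent, normal $k$-subgroup. A connected, smooth, unipotent $k$-group is *wound* if it does not contain $\mathbb G_a$. The group $G^{\mathrm{sm,lin}}$ is *quasi-reductive* if $\mathscr R_u(G)$ is wound, and *pseudo-reductive* if $\mathscr R_u(G)=1$.

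**Definition 1.1.1.** For a finite $k$-algebra $A$, set $T_A:=\mathrm{Res}_{A/k}(\mathbb G_m)$. A *symbol of $A$* with values in a $k$-group $H$ is a $k$-morphism $s\colon T_A\times T_A\to H$ that is a homomorphism in each variable and satisfies $s(x,1-x)=1$ whenever $x$ and $1-x$ are points of $T_A$. We write $\mathrm{Sym}(A,H)$ for the set of these.

**Theorem 1.1.2** (Theorem 4.2.2). *For a smooth $k$-group scheme $G$, the following are equivalent.*

1. *For every geometrically regular $k$-scheme $S$ of dimension $2$ and every closed $Z\subset S$ of codimension $2$, restriction is an equivalence*
$$\{G\text{-torsors over }S\}\xrightarrow{\ \sim\ }\{G\text{-torsors over }S\setminus Z\}.$$
2. *The group $G^{\mathrm{sm,lin}}$ is quasi-reductive, and no finite extension of $k^s$ has a nontrivial symbol with values in $\mathscr R_u(G)_{k^s}$.*

The condition on symbols is not automatic.

**Example 1.1.3.** Let $a,b\in k$ be $p$-independent, and consider
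$$V:=\Big\{x_{p-1,p-1}=\sum_{0\le i,j<p}a^ib^jx_{ij}^p\Big\}\le\mathbb G_a^{p^2}.$$
This is a form of $\mathbb G_a^{p^2-1}$. It is wound: the leading coefficients of a nonconstant polynomial solution would give a $k^p$-linear relation among the $a^ib^j$. Set $u_1:=t_1^p-a$ and $u_2:=t_2^p-b$. Since $\sum_i a^it_1^{p(p-1-i)}=u_1^{p-1}$, and likewise for $u_2$, the functions
$$x_{ij}:=\frac{t_1^{p-1-i}\,t_2^{p-1-j}}{u_1u_2}$$
define a point of $V$ over $\{u_1u_2\ne0\}\subset\mathbb A^2_k$. This point glues the trivial $V$-torsors over $\{u_1\ne0\}$ and $\{u_2\neq0\}$. The resulting torsor does not extend across the point $\{u_1=u_2=0\}$, because its last coordinate is the nonzero Čech class $1/(u_1u_2)$.

**1.1.4. Known cases.** The equivalence in Theorem 1.1.2 (1) was known in the following cases.

- When $G$ is reductive, by [CTS79, §6].
- When $G^{\mathrm{sm,lin}}$ is pseudo-reductive, or when it is quasi-reductive and each point of $Z$ lies on a geometrically regular subscheme of positive codimension, by [BČS25, Theorem 4.4.1].
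- When $G$ has no nontrivial unirational subgroup, and for some special classes of wound groups, by [BČS25, Theorems 4.2.1 and 4.3.1].

The necessity of quasi-reductivity is [BČS25, Remark 4.4.2]. We show in Corollary 4.1.4 that the hypothesis on the point in the second item is optimal: at every closed point of a smooth surface where it fails, extension fails for some wound group.

Our work also builds on that of Rosengarten [Ros23], who studied morphisms from products of rational curves to wound groups that vanish on the axes. The group $V$ appears there, as do multi-additive pairings of the kind that underlies Example 1.1.3. Groups such as $V$ represent logarithmic differential forms in Kato's duality theory [Kat86], and Overkamp [Ove24] used them to disprove a conjecture about Néron models.

### 1.2. The purity isomorphism

Theorem 1.1.2 rests on a finer statement about a single point.

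**Theorem 1.2.1.** *Suppose that $k$ is separably closed. Let $z$ be a closed point of a smooth $k$-surface, let $\ell$ be its residue field, and let $S^\circ$ be the punctured spectrum of the Henselization at $z$.*

**(a)** (Theorem 3.1.2). *For a commutative, $p$-torsion, wound $k$-group $W$,*
$$H^1(S^\circ,W)\cong\mathrm{Sym}(\ell,W).$$

**(b)** (Theorem 4.1.3). *For a smooth $k$-group scheme $G$, we have $H^1(S^\circ,G)=\{*\}$ if and only if $\mathscr R_u(G)$ is wound and $\mathrm{Sym}(\ell,\mathscr R_u(G))=\{1\}$.*

In particular, whether torsors extend across $z$ depends only on the residue field of $z$.

To prove (a), we show that the two-dimensional residue identifies $H^2_z(\mathscr O)$, together with its Frobenius, with the $\mathbb G_a$-valued symbols of the infinitesimal neighborhoods of $z$. Woundness then forces a $W$-valued symbol to descend to $z$ itself.

### 1.3. The classification of quasi-semisimple groups

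A $k$-group is *quasi-semisimple* if it is quasi-reductive and perfect. It is *simply connected* if so is the largest reductive quotient of its base change to $\overline k$. These groups form the core case of the argument of [BČS25]. The pseudo-reductive ones are described in [CGP15] and [CP16]. For $p\ge5$, we describe the rest.

**Theorem 1.3.1** (Proposition 2.2.2 and Theorem 5.2.1). *Suppose that $k$ is separably closed.*

**(a)** *For each finite extension $\ell/k$, there is a commutative wound $k$-group $\mathbf K_2(\ell/k)$ such that $\mathrm{Hom}(\mathbf K_2(\ell/k),W)\cong\mathrm{Sym}(\ell,W)$, functorially in wound $k$-groups $W$.*

**(b)** *If $p\ge5$, then the simply connected quasi-semisimple $k$-groups are precisely the central extensions*
$$1\to W\to G\to\prod_i\mathrm{Res}_{\ell_i/k}(G_i')\to1$$
*obtained from the Brylinski–Deligne extensions by pushout to a wound quotient $W$ of $\prod_i\mathbf K_2(\ell_i/k)$. Here the $\ell_i/k$ are finite extensions, and each $G_i'$ is a simply connected, almost simple $\ell_i$-group.*

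Consequently, for $p\ge5$, such a group satisfies the conditions of Theorem 1.1.2 only when it is pseudo-reductive (Corollary 5.2.2). Thus the hypothesis on the group in §1.1.4 is optimal for this class as well.

### 1.4. Scope

Our results concern extending a given torsor. They do not address the purity conjecture of Colliot-Thélène and Sansuc, in which one may modify the torsor along divisors. Nor do they address the ramified case of the Grothendieck–Serre conjecture, whose unramified case was proved by Liu [Liu26]. We do not treat nonsmooth groups, and we do not prove a version of Theorem 1.3.1 (b) for $p\le3$.

### 1.5. Notation and conventions

Throughout, $k$ has characteristic $p>0$. In characteristic $0$ there are no nontrivial wound groups, and the extension problem is settled in [BČS25]. The formation of $G^{\mathrm{sm,lin}}$ and of $\mathscr R_u(G)$, as well as woundness, is insensitive to separable field extensions [BČS25, §2.1.2]. Over a separably closed field, rational points are dense in smooth schemes, so we check identities between morphisms on them. We also use the following facts.

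- **(U1)** A morphism from a geometrically integral $k$-variety to an affine $k$-group of finite type, with image containing $1$, generates a connected, smooth, closed $k$-subgroup. The $\overline k$-points of this subgroup are generated by the image [Bor91, 2.2].
- **(U2)** Every $k$-morphism from an affine space to a wound group is constant [CGP15, B.2.1, B.3.2].
- **(U3)** The quotient of a unipotent group by a closed subgroup is affine [BČS25, Lemma 2.3.4].
- **(U4)** For infinite $k$, a connected, smooth, commutative, $p$-torsion, unipotent $k$-group is the kernel of a smooth surjection $P\colon\mathbb G_a^r\to\mathbb G_a$ given by a $p$-polynomial [CGP15, B.1.13].

## 2. Algebraic Steinberg symbols

In this section, $k$ is separably closed. In §2.1 we give generators for $K_2$ of an Artinian algebra. We use them in §2.2 to build $\mathbf K_2(\ell/k)$, and in §2.3 to compute the symbols with values in $\mathbb G_a$.

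### 2.1. Generators for $K_2$ of an Artinian algebra

**2.1.1. Dennis–Stein symbols.** Let $B$ be a local ring with infinite residue field. The group $K_2(B)$ is the quotient of $B^\times\otimes B^\times$ by the Steinberg relations [vdK77]. For $a,b\in B$ with $1-ab\in B^\times$, it contains the Dennis–Stein symbol $\langle a,b\rangle$, which equals $\{1-ab,b\}$ if $b$ is a unit. By [Wei13, III.5.11],
$$\langle a,b\rangle=-\langle b,a\rangle,\tag{D1}$$
$$\langle a,b\rangle+\langle a,c\rangle=\langle a,b+c-abc\rangle,\tag{D2}$$
$$\langle a,bc\rangle=\langle ab,c\rangle+\langle ac,b\rangle.\tag{D3}$$
For $a,b$ in the maximal ideal, (D2) with $c=1$ gives
$$\langle a,b\rangle=\{(1-a)(1-ab),\,1+b-ab\}.\tag{2.1.1.1}$$

Now let $B$ be a finite local $\overline k$-algebra with maximal ideal $\mathfrak m=(x_1,\dots,x_r)$, and set
$$\overline K(B):=K_2(B)/\{\overline k^\times,B^\times\}.$$
A symbol of $B$ with values in a commutative unipotent group $W$ induces a homomorphism $\overline K(B)\to W(\overline k)$, because $\overline k^\times$ is $p$-divisible and a power of $p$ kills $W$.

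Let $F^n\subset\overline K(B)$ be generated by the $\langle a,b\rangle$ with $a\in\mathfrak m^i$, $b\in\mathfrak m^j$, $j\ge1$, and $i+j\ge n$. We have $F^n=0$ for large $n$. The next lemma is a standard computation.

**Lemma 2.1.2.** *We have $\overline K(B)=F^2$. For $n\ge2$, the group $F^n/F^{n+1}$ is generated by the $\langle\alpha\mu,x_i\rangle$, where $\alpha\in\overline k$ and $\mu$ is a monomial of degree $n-1$. Modulo $F^{n+1}$, these elements are additive in $\alpha$.*

*Proof.* Every unit is a constant times some $1-b$ with $b\in\mathfrak m$, and $\{u,1-b\}=\langle u,b/u\rangle$. Thus $\overline K(B)=F^1$.

Let $a,a'\in\mathfrak m^i$ and $b,b'\in\mathfrak m^j$ with $j\ge1$. Applying (D2) twice, and using (D1) for the second line, we get
$$\begin{aligned}\langle a,b\rangle+\langle a,b'\rangle&=\langle a,b+b'\rangle+\langle a,e\rangle&&\text{with }e\in(abb')\subset\mathfrak m^{j+1},\\ \langle a,b\rangle+\langle a',b\rangle&=\langle a+a',b\rangle+\langle e',b\rangle&&\text{with }e'\in(aa'b)\subset\mathfrak m^{i+1}.\end{aligned}$$
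Hence $\langle a,b\rangle$ is biadditive modulo $F^{i+j+1}$, and we may take $a$ and $b$ to be scalar multiples of monomials. We then expand the second entry by (D3), noting that $\langle c,\beta\rangle=0$ in $\overline K(B)$ for $\beta\in\overline k^\times$. This gives the stated generators for every $n\ge1$. For $n=1$ they vanish, so $F^1=F^2$. ∎

### 2.2. The universal wound symbol

**Lemma 2.2.1.** *Let $A$ be a finite local $k$-algebra with residue field $\ell$, and let $s$ be a symbol of $A$ with values in a unipotent $k$-group $U$.*

**(a)** *The subgroup generated by $s$ is connected, smooth, and commutative.*

**(b)** *If $s\ne1$, then some $s^{p^j}$ is a nontrivial symbol with values in a connected, smooth, commutative, $p$-torsion subgroup of $U$.*

**(c)** *If $U$ is wound, then $s$ comes from a unique symbol of $\ell$.*

*Proof.* Expanding $s(xx',yy')$ in two ways shows that $s(x,y')$ commutes with $s(x',y)$. With (U1), this gives (a). Part (b) follows because a power of $p$ kills $U$.

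For (c), a linear section of $A\to\ell$ identifies the scheme $T_A$ with the product of $T_\ell$ and an affine space. By (U2), $s$ factors through $T_\ell\times T_\ell$. The defining identities descend because $T_A(k)\to T_\ell(k)$ is surjective. ∎

**Proposition 2.2.2.** *For a finite extension $\ell/k$, there are a commutative wound $k$-group $\mathbf K_2(\ell/k)$ and a symbol $\sigma$ of $\ell$ that generates it, such that every symbol of $\ell$ with values in a wound $k$-group is the image of $\sigma$ under a unique homomorphism.*

*Proof.* Consider the pairs $(W,s)$ of a wound group and a symbol of $\ell$ that generates it. Each such $W$ is commutative by Lemma 2.2.1.

By Lemma 2.1.2, every element of $\overline K(\ell\otimes_k\overline k)$ is a sum of terms $\langle\alpha\mu,x_i\rangle$ with $\mu$ a nonzero monomial of positive degree, in which each pair $(\mu,i)$ occurs at most once. By (2.1.1.1), it is therefore a sum of $N$ Steinberg symbols, where $N$ depends only on $\ell$. The sum of $N$ copies of $s$ is thus a surjection $T_\ell^{2N}\to W$, and it embeds $k(W)$ into $k(T_\ell^{2N})$.

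Any two pairs $(W,s)$ and $(W',s')$ are dominated by a third one, the subgroup of $W\times W'$ generated by $(s,s')$. Hence these subfields form a directed family. Their union is finitely generated over $k$, so it is the function field of a single pair $(\mathbf K_2(\ell/k),\sigma)$.

For any $(W,s)$, the subgroup generated by $(\sigma,s)$ maps birationally, and therefore isomorphically, onto $\mathbf K_2(\ell/k)$. It is the graph of the required homomorphism. ∎

### 2.3. The residue symbol

The following construction is the residue pairing familiar from higher local class field theory [Par84].

**2.3.1. The construction.** Let $z\in\mathbb A^2_k$ be the closed point with coordinates $\theta_1,\theta_2\in\overline k$. For a power $q>1$ of $p$ with $\theta_1^q,\theta_2^q\in k$, set
$$u_i:=t_i^q-\theta_i^q\qquad\text{and}\qquad A_q:=k[t_1,t_2]/(u_1,u_2).$$
The local cohomology group $\mathcal H:=H^2_z(\mathbb A^2_k,\mathscr O)$ is the increasing union, over such $q$, of the subspaces $\frac1{u_1u_2}A_q$.

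The derivations $\partial_i:=\partial/\partial t_i$ act on $A_q$. For $c=g/(u_1u_2)\in\mathcal H$ and points $f,f'$ of $T_{A_q}$, let $s_c(f,f')$ be the coefficient of $(t_1t_2)^{q-1}$ in
$$g\cdot\frac{\partial_1f\,\partial_2f'-\partial_2f\,\partial_1f'}{ff'}$$
with respect to the basis $\{t_1^it_2^j\}_{0\le i,j<q}$. Then $s_c\in\mathrm{Sym}(A_q,\mathbb G_a)$.

Over $\overline k$, set $x:=t_1-\theta_1$ and $y:=t_2-\theta_2$. Then $\mathcal H_{\overline k}$ has the basis $\{x^{-a}y^{-b}\}_{a,b\ge1}$, and $s_c(f,f')$ is the coefficient of $\frac{dx}x\wedge\frac{dy}y$ in $c\cdot d\log f\wedge d\log f'$. In particular, $s_c$ is compatible with increasing $q$.

**Theorem 2.3.2.** *The map $c\mapsto s_c$ is a $k$-linear isomorphism*
$$\mathcal H\xrightarrow{\ \sim\ }\varinjlim_q\mathrm{Sym}(A_q,\mathbb G_a),$$
*and $s_{c^p}=s_c^p$.*

*Proof.* The space $\mathrm{Sym}(A_q,\mathbb G_a)$ is cut out of the coordinate ring of $T_{A_q}^2$ by linear conditions, so its formation commutes with field extensions. We may therefore assume that $k=\overline k$, so that $A_q=k[x,y]/(x^q,y^q)$.

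Lift $f,f'$ to $k[[x,y]]^\times$ and write
$$d\log f\wedge d\log f'=\sum\omega_{a,b}\,x^ay^b\,\frac{dx}x\wedge\frac{dy}y.$$
Then $s_{x^{-a}y^{-b}}(f,f')=\omega_{a,b}$. The Cartier operator fixes logarithmic forms, so $\omega_{pa,pb}=\omega_{a,b}^p$. This proves that $s_{c^p}=s_c^p$. Moreover, for scalars $X,Y\ne0$, geometric series give
$$s_{x^{-a}y^{-b}}(X-x,\,Y-y)=X^{-a}Y^{-b}.\tag{2.3.2.1}$$

The torus $\mathbb G_m^2$ acts on $A_q$ by scaling $x$ and $y$, so $\mathrm{Sym}(A_q,\mathbb G_a)$ is the direct sum of its weight spaces. The symbol $s_{x^{-a}y^{-b}}$ has weight $(a,b)$, and it is nonzero by (2.3.2.1). It remains to show that the space of weight $(a,b)$ has dimension at most $1$ if $a,b\ge1$, and vanishes otherwise.

Let $s$ have weight $(a,b)$, and view it also as a homomorphism $\overline K(A_q)\to k$. For $m,n\ge0$ with $m+n\ge2$, set
$$e_1^{m,n}(\alpha):=s\langle\alpha x^{m-1}y^n,x\rangle,\qquad e_2^{m,n}(\alpha):=s\langle\alpha x^my^{n-1},y\rangle,$$
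with the convention that $e_1^{0,n}=e_2^{m,0}=0$. By (2.1.1.1), these are polynomials in $\alpha$ without constant term. They have the following properties.

**(i)** We have $me_1^{m,n}+ne_2^{m,n}=0$. This follows by expanding $0=\langle\alpha,x^my^n\rangle$ by (D3).

**(ii)** Both vanish if $p$ divides $m$ and $n$. Indeed, (D1) and (D2) give $p\langle h,x\rangle=\langle h^px^{p-1},x\rangle$. We apply this with $h=\alpha^{1/p}x^{m/p-1}y^{n/p}$, and argue likewise for $y$.

**(iii)** If $\alpha^j$ occurs in $e_i^{m,n}$, then $(a,b)=j\cdot(m,n)$. Indeed, scaling $x$ by $\lambda$ and $y$ by $\nu$ and using (D3), we get $e_i^{m,n}(\lambda^m\nu^n\alpha)=\lambda^a\nu^be_i^{m,n}(\alpha)$.

Suppose that $s\ne0$. By Lemma 2.1.2, some $e_i^{m,n}$ is nonzero; choose one with $m+n$ maximal. By the same lemma, $s$ kills $F^{m+n+1}$, and so $e_i^{m,n}$ is additive. The exponent $j$ in (iii) is therefore a power of $p$. By (ii), $(m,n)$ is the unique pair outside $p\mathbb Z^2$ of which $(a,b)$ is a $p$-power multiple. In particular, $(m,n)$ does not depend on $s$.

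It follows that $s\mapsto(e_1^{m,n}(1),e_2^{m,n}(1))$ is injective on the space of weight $(a,b)$. By (i), its image lies in a line. If $a=0$, then $m=0$ and $p\nmid n$, so (i) forces the image to vanish. The case $b=0$ is symmetric. ∎

**Corollary 2.3.3.** *If a finite extension $\ell/k$ is generated by one element, then every symbol of $\ell$ with values in a unipotent $k$-group is trivial.*

*Proof.* By Lemma 2.2.1 (b) and (U4), we may assume that the group is $\mathbb G_a$. Write $\ell=k(\theta_1)$ and take $\theta_2=0$. The pullback of the symbol to $A_q$ is invariant under scaling $y$, so its weights have the form $(a,0)$. By Theorem 2.3.2, no such weight occurs. ∎

For wound groups, this corollary is also a case of Rosengarten's rigidity theorem [Ros23, Theorem 1.2].

## 3. Torsors under unipotent groups

In this section, $k$ is separably closed. We compute torsors under commutative, $p$-torsion groups in §3.1, and then pass to all connected, smooth, unipotent groups in §3.2.

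### 3.1. The commutative, $p$-torsion case

**3.1.1. The local setting.** Let $z$ be a closed point of a smooth $k$-surface, with residue field $\ell$ and Henselian local ring $R$. Set $S:=\mathrm{Spec}(R)$ and $S^\circ:=S\setminus\{z\}$. The ring $R$ is strictly Henselian, so torsors over $S$ under smooth groups are trivial.

Choose étale coordinates $t_1,t_2$ at $z$, with values $\theta_1,\theta_2\in\ell$. The extension $\ell/k(\theta_1,\theta_2)$ is both separable and purely inseparable, so it is trivial. Thus $R$ is the Henselization of $\mathbb A^2_k$ at the point $(\theta_1,\theta_2)$. We use the notation of §2.3.1, so that $H^1(S^\circ,\mathscr O)=\mathcal H$.

Set $C_i:=\mathbb P^1_k\setminus\{u_i=0\}$. A $k$-morphism from $C_1\times C_2$ to a $k$-group $H$ is *bipointed* if it is trivial on $\{\infty\}\times C_2$ and on $C_1\times\{\infty\}$. Such a morphism glues the trivial $H$-torsors over $S[1/u_1]$ and $S[1/u_2]$ to an $H$-torsor over $S^\circ$. We call $H$ *rigid at $(\theta_1,\theta_2)$* if every bipointed morphism to $H$ is trivial.

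**Theorem 3.1.2.** *Let $W$ be a connected, smooth, commutative, $p$-torsion, unipotent $k$-group.*

**(a)** *Gluing identifies the group of bipointed morphisms $C_1\times C_2\to W$ with $H^1(S^\circ,W)$.*

**(b)** *If $W$ is wound, then $s\mapsto s(t_1-\theta_1,t_2-\theta_2)$ identifies $\mathrm{Sym}(\ell,W)$ with the same group.*

*Proof.* Write $W=\mathrm{Ker}(P\colon\mathbb G_a^r\to\mathbb G_a)$ as in (U4). We have $H^0(S^\circ,\mathscr O)=R$, and $P\colon R^r\to R$ is surjective because $R$ is strictly Henselian. The cohomology sequence gives
$$H^1(S^\circ,W)=\mathrm{Ker}(P\colon\mathcal H^r\to\mathcal H).\tag{3.1.2.1}$$

(a) We split off polar parts, as in the proof of [BČS25, Lemma 4.2.2]. Let $N_i\subset\mathscr O(C_i)$ be the space of functions that vanish at $\infty$. Euclidean division gives $k[t_i,1/u_i]=k[t_i]\oplus N_i$, and hence $N_1\otimes_kN_2\xrightarrow{\sim}\mathcal H$. The source is the space of bipointed functions, and the isomorphism commutes with $p$-th powers. Thus (a) follows from (3.1.2.1).

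(b) Theorem 2.3.2 identifies the right side of (3.1.2.1) with $\varinjlim_q\mathrm{Sym}(A_q,W)$. By Lemma 2.2.1 (c), this is $\mathrm{Sym}(\ell,W)$. By (2.3.2.1), the identification is given by the stated formula. ∎

### 3.2. The general case

A connected, smooth, unipotent $k$-group $U$ has a largest connected, smooth, central, $p$-torsion $k$-subgroup $U_1$, its *cc$k$p kernel*. It is nontrivial if $U$ is [CGP15, §B.3]. By iterating, we get a finite filtration $1=U_0\le U_1\le U_2\le\cdots$ of $U$.

The following argument is modeled on [CGP15, Proposition B.3.2] and [BČS25, Lemma 2.7.5].

**Lemma 3.2.1.** *If $U_1$ is rigid at $(\theta_1,\theta_2)$, then so are $U$, $U/U_1$, and every $U_i/U_{i-1}$.*

*Proof.* Suppose that $U$ is not rigid. Among the nontrivial bipointed morphisms to $U$, choose an $f$ with values in $U_i$ for the least possible $i$. For $g\in U(k)$, the morphisms $[g,f]$ and $f^p$ are bipointed and take values in $U_{i-1}$, so they are trivial. By (U1), $f$ then generates a connected, smooth, central, $p$-torsion subgroup. Thus $f$ takes values in $U_1$, a contradiction. Hence $U$ is rigid.

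Now let $f\colon C_1\times C_2\to U/U_1$ be bipointed. The morphisms $h\mapsto[g,h]$ and $h\mapsto h^p$ descend to morphisms $U/U_1\to U$. Their compositions with $f$ are bipointed, hence trivial. The geometrically integral variety $(C_1\times C_2)\times_{U/U_1}U$ therefore generates a connected, smooth, central, $p$-torsion subgroup of $U$. This subgroup lies in $U_1$, so $f$ is trivial.

Thus $U/U_1$ is rigid, and so is its subgroup $U_2/U_1$. We conclude by induction. ∎

**Theorem 3.2.2.** *For a connected, smooth, unipotent $k$-group $U$, we have $H^1(S^\circ,U)=\{*\}$ if and only if $U$ is wound and $\mathrm{Sym}(\ell,U)=\{1\}$. In this case, every $U_i/U_{i-1}$ is rigid at $(\theta_1,\theta_2)$.*

*Proof.* Suppose that $U$ is wound and that $\mathrm{Sym}(\ell,U)=\{1\}$. Then $U_1$ is rigid by Theorem 3.1.2 (b), so every $U_i/U_{i-1}$ is rigid by Lemma 3.2.1. By Theorem 3.1.2 (a), these subquotients have no nontrivial torsors over $S^\circ$. Neither, then, does $U$.

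Conversely, suppose that one of the two conditions fails. Then some smooth subgroup $W\le U$ has a nontrivial torsor $E$ over $S^\circ$. Indeed, if $U$ is not wound, we take $W\simeq\mathbb G_a$. Otherwise, we use Lemma 2.2.1 (b) and Theorem 3.1.2.

If $E$ induced the trivial $U$-torsor, then it would be the pullback of $U\to U/W$ along an $S^\circ$-point of $U/W$. By (U3), this point extends to $S$. Then $E$ would extend to $S$ and be trivial, a contradiction. ∎

## 4. Purity for torsors under smooth groups

In §4.1 we reduce from smooth groups to their unipotent radicals. In §4.2 we pass from smooth surfaces to arbitrary geometrically regular schemes.

### 4.1. The criterion at a point

**4.1.1. The known extension results.** Let $S$ be a geometrically regular $k$-scheme, let $Z\subset S$ be closed of codimension $\ge2$, and let $G$ be a smooth $k$-group scheme. Restriction of $G$-torsors from $S$ to $S\setminus Z$ is an equivalence in each of the following cases.

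- **(i)** $G^{\mathrm{sm,lin}}=1$ [BČS25, Theorem 4.2.1].
- **(ii)** $\dim S=2$ and $G^{\mathrm{sm,lin}}$ is pseudo-reductive [BČS25, Theorem 4.4.1 (i)].
- **(iii)** $G$ is unipotent and $Z$ has codimension $\ge3$ [BČS25, Lemma 4.2.2 (a)].

**Lemma 4.1.2.** *Let $S$ be a strictly Henselian, local, geometrically regular $k$-scheme of dimension $\ge2$, with punctured spectrum $S^\circ$. Let $G$ be a smooth $k$-group scheme.*

**(a)** *We have $G(S)=G(S^\circ)$.*

**(b)** *For a smooth, closed, normal subgroup $N\le G$, the map $H^1(S^\circ,N)\to H^1(S^\circ,G)$ has trivial kernel.*

**(c)** *If $\dim S=2$, then $H^1(S^\circ,G)=\{*\}$ if and only if $H^1(S^\circ,\mathscr R_u(G))=\{*\}$.*

*Proof.* (a) The restriction map is injective because $G$ is separated. The image of a $g\in G(S^\circ)$ in $G/G^{\mathrm{sm,lin}}$ extends to $S$ by §4.1.1 (i), and it then lifts to $G(S)$ by smoothness. We may therefore assume that $g$ lies in the affine group $G^{\mathrm{sm,lin}}$, in which case it extends to $S$.

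(b) A torsor in the kernel is the pullback of $G\to G/N$ along an $S^\circ$-point of $G/N$. By (a), this point extends to $S$, so the torsor is trivial.

(c) The "only if" follows from (b). The "if" follows from §4.1.1 (ii) applied to $G/\mathscr R_u(G)$. ∎

**Theorem 4.1.3.** *In the setting of §3.1.1, a smooth $k$-group scheme $G$ satisfies $H^1(S^\circ,G)=\{*\}$ if and only if $\mathscr R_u(G)$ is wound and $\mathrm{Sym}(\ell,\mathscr R_u(G))=\{1\}$.*

*Proof.* Combine Lemma 4.1.2 (c) with Theorem 3.2.2. ∎

**Corollary 4.1.4.** *In the setting of §3.1.1, the following are equivalent.*

1. *We have $H^1(S^\circ,G)=\{*\}$ for every quasi-reductive $k$-group $G$.*
2. *The extension $\ell/k$ is generated by one element.*
3. *The point $z$ lies on a smooth, locally closed curve in the surface.*

*Proof.* Consider the exact sequence
$$\mathfrak m_z/\mathfrak m_z^2\to\Omega^1_{R/k}\otimes\ell\to\Omega^1_{\ell/k}\to0.$$
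Condition (3) says that the first map is nonzero, that is, $\dim_\ell\Omega^1_{\ell/k}\le1$. For a finite, purely inseparable extension, this dimension is the minimal number of generators. Thus (2) and (3) are equivalent. Moreover, (2) implies (1) by Corollary 2.3.3 and Theorem 4.1.3.

If (2) fails, then $\ell=k(\theta_1,\theta_2)$ has degree $p^2$ over $k':=k\ell^p$. Hence $a:=\theta_1^p$ and $b:=\theta_2^p$ are $p$-independent in $k'$. Example 1.1.3 gives a wound $k'$-group $V$ and a nontrivial bipointed morphism $(C_1\times C_2)_{k'}\to V$.

The $k$-group $W:=\mathrm{Res}_{k'/k}(V)$ is smooth, connected [CGP15, A.5.9], commutative, and $p$-torsion. By adjunction, it is wound and is not rigid. Theorem 3.1.2 (a) gives $H^1(S^\circ,W)\ne0$, so (1) fails. ∎

### 4.2. Arbitrary geometrically regular schemes

**Lemma 4.2.1.** *Suppose that $k$ is separably closed. Let $W$ be a connected, smooth, commutative, $p$-torsion, unipotent $k$-group that is rigid at every $(\theta_1,\theta_2)\in\overline k^2$. Let $(R,\mathfrak m)$ be a strictly Henselian, geometrically regular, local $k$-algebra of dimension $2$. Then every $W$-torsor over the punctured spectrum of $R$ is trivial.*

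*Proof.* As in (3.1.2.1), we need to show that $P\colon H^2_{\mathfrak m}(R)^r\to H^2_{\mathfrak m}(R)$ is injective.

We first check that $W$ remains rigid at every point over any separably closed field $k'$ that is separable over $k$. A bipointed $k'$-morphism to $W$ has coordinates of the form
$$\frac{\sum_{0\le i,j<q}\gamma_{ij}t_1^it_2^j}{(t_1^q-a_1)(t_2^q-a_2)}\qquad\text{with }\gamma_{ij},a_1,a_2\in k'.$$
Suppose that some coefficient $\gamma$ is nonzero. The $k$-subalgebra of $k'$ generated by $\gamma^{-1}$, the $a_i$, and all the coefficients is geometrically reduced, so it has a $k$-point. Specializing at this point contradicts our assumption.

By Popescu's theorem [SP, Tag 07GC], $R$ is a filtered colimit, along local maps, of local rings $R_i$ of smooth $k$-schemes. Write $\mathfrak m=(f,g)$. An element of the kernel of $P$ descends to an element of $H^2_{(f,g)}(R_i)^r$ that is killed by $P$, for some $i$ and some lifts of $f,g$ to $R_i$.

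These lifts have no common factor, so they form a regular sequence. The module $H^2_{(f,g)}(R_i)$ is then a union of the Cohen–Macaulay modules $R_i/(f^n,g^n)$. It therefore embeds into the product of its localizations at the minimal primes over $(f,g)$. We are reduced to proving the injectivity for the local ring $R'$ at a point $w$ of codimension $2$ in a smooth $k$-scheme of some dimension $d$.

Choose étale coordinates $t_1,\dots,t_d\in R'$. The residue field of $w$ has transcendence degree $d-2$. By successively adding $p$-th powers to $t_3,\dots,t_d$, we make their residues algebraically independent without changing their differentials. The strict Henselization of $R'$ is then the Henselization of $\mathbb A^2_{k'}$ at a closed point, where $k':=k(t_3,\dots,t_d)^s$.

Over this ring, the injectivity follows from Theorem 3.1.2 (a) and the rigidity of $W_{k'}$. It descends to $R'$ by faithful flatness. ∎

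We now allow $k$ to be any field of characteristic $p$.

**Theorem 4.2.2.** *For a smooth $k$-group scheme $G$, conditions (1) and (2) of Theorem 1.1.2 are equivalent.*

*Proof.* Set $U:=\mathscr R_u(G)_{k^s}$.

Suppose that (1) holds. We apply it to the Henselizations of $\mathbb A^2_{k^s}$ at its closed points. By Theorem 4.1.3, $U$ is wound, and $\mathrm{Sym}(\ell,U)=\{1\}$ whenever $\ell/k^s$ is finite and generated by two elements. A nontrivial symbol of an arbitrary finite extension $\ell$ is nontrivial at some $(x,y)\in\ell^\times\times\ell^\times$, so it restricts to a nontrivial symbol of $k^s(x,y)$. Hence (2) holds.

Suppose that (2) holds. By étale descent and spreading out, it suffices to prove (1) when $S$ is strictly Henselian local and $Z$ is its closed point. Such an $S$ is geometrically regular over $k^s$. Full faithfulness follows from Lemma 4.1.2 (a).

By Theorem 3.2.2, each $U_i/U_{i-1}$ is rigid at every point. Lemma 4.2.1 then gives $H^1(S^\circ,U)=\{*\}$, and Lemma 4.1.2 (c) gives $H^1(S^\circ,G)=\{*\}$. This is the essential surjectivity. ∎

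**Corollary 4.2.3.** *Every quasi-reductive $k$-group satisfies the conditions of Theorem 1.1.2 if and only if $[k:k^p]\le p$.*

*Proof.* If $[k:k^p]\le p$, then every finite extension of $k^s$ is generated by one element, and Corollary 2.3.3 applies. Otherwise, Example 1.1.3 applies. ∎

**Corollary 4.2.4.** *Torsors under a smooth $k$-group scheme $G$ extend uniquely across every closed subset of codimension $\ge2$ in every geometrically regular $k$-scheme if and only if $G$ satisfies the conditions of Theorem 1.1.2 and $G^{\mathrm{sm,lin}}$ is solvable.*

*Proof.* By étale descent and Noetherian induction, as in the proof of [BČS25, Theorem 4.1.3], the extension property amounts to the vanishing of $H^1(S^\circ,G)$ for all $S$ as in Lemma 4.1.2. We may assume that $k=k^s$. By §4.1.1 (i) and Lemma 4.1.2 (b), we may also assume that $G=G^{\mathrm{sm,lin}}$. Theorem 4.2.2 handles dimension $2$, so it remains to treat $\dim S\ge3$ for quasi-reductive $G$.

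If $G$ is solvable, then $G/\mathscr R_u(G)$ is commutative [CGP15, 1.2.3]. Thus $G$ is an iterated extension of smooth unipotent groups and a split torus. The vanishing follows from §4.1.1 (iii) and from $\mathrm{Pic}(S^\circ)=0$.

Suppose that $G$ is not solvable. By [BČS25, Lemma 7.1.5], it has a split reductive subgroup $L$ such that $L_{\overline k}$ maps isomorphically onto the largest reductive quotient of $G_{\overline k}$. A root of $L$ gives a homomorphism $\mathrm{SL}_2\to L$ with finite central kernel. Let $M$ be its image.

Let $S$ be the Henselization of $\mathbb A^3_k$ at the origin. The kernel of $(t_1,t_2,t_3)\colon\mathscr O^3\to\mathscr O$ is a vector bundle of rank $2$ over $S^\circ$ with trivial determinant, and it is not free over $S^\circ_{\overline k}$. If the induced $G$-torsor were trivial, then so would be the induced $L$-torsor over $S^\circ_{\overline k}$. Since $L/M$ is affine, the induced $M$-torsor would be trivial there too. The vector bundle would then be a sum of two line bundles over $S^\circ_{\overline k}$, hence free, a contradiction. ∎

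## 5. The structure of quasi-semisimple groups

In §5.1 we match symbols with central extensions. In §5.2 we deduce the classification.

### 5.1. Central extensions of restrictions of scalars

**5.1.1. The classical inputs.** Let $G'$ be a split, simply connected, almost simple group over a separably closed field $\ell$ of odd characteristic, and let $\alpha$ be a long root.

- **(i)** By Steinberg [Ste68, §§6–7] and Matsumoto [Mat69], the abstract group $G'(\ell)$ has a universal central extension with kernel $K_2(\ell)$. In the symplectic case, this uses that every element of $\ell$ is a square.
- **(ii)** By Brylinski–Deligne [BD01, §4], $G'$ has a canonical central extension by $\mathcal K_2$ in the category of Zariski sheaves of groups on smooth $\ell$-schemes.

In both extensions, with a suitable choice of sign, the commutator of lifts of $\alpha^\vee(x)$ and $\alpha^\vee(y)$ is $\{x,y\}^2$.

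**Proposition 5.1.2.** *Suppose that $k$ is separably closed and that $p$ is odd. Let $H=\prod_i\mathrm{Res}_{\ell_i/k}(G'_i)$, with $\ell_i/k$ finite and $G'_i$ simply connected and almost simple. For a commutative wound $k$-group $W$, the group of classes of central extensions of $H$ by $W$ is naturally isomorphic to $\bigoplus_i\mathrm{Sym}(\ell_i,W)$.*

*Proof.* The factors of $H$ are perfect [CGP15, 1.3.4]. In a central extension, the commutator pairing between two distinct factors is bimultiplicative, so it is trivial. We may therefore assume that $H=\mathrm{Res}_{\ell/k}(G')$.

Let $E$ be a central extension of $H$ by $W$. Its commutator map descends to a $k$-morphism $\kappa\colon H\times H\to E$. Since $p$ is odd, multiplication by $2$ is an automorphism of $W$. We define a bimultiplicative morphism $s_E\colon T_\ell\times T_\ell\to W$ by
$$2s_E(x,y):=\kappa(\alpha^\vee(x),\alpha^\vee(y)).$$
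The group $E(k)$ is a central extension of $H(k)=G'(\ell)$ by $W(k)$. By §5.1.1 (i), it is classified by a homomorphism $\varphi\colon K_2(\ell)\to W(k)$, and $s_E(x,y)=\varphi(\{x,y\})$ on $k$-points. Thus $s_E$ is a symbol. The map $E\mapsto s_E$ is additive, and we show that it is bijective.

For injectivity, suppose that $s_E=0$. Then $\varphi=0$, so there is a homomorphic section $\rho\colon H(k)\to E(k)$. Fix $\lambda\in k^\times$ with $\lambda^2\ne1$. For a root $\beta$ with root homomorphism $x_\beta$, and for $v\in\ell$, we have
$$\rho(x_\beta(v))=\kappa\big(\beta^\vee(\lambda),\,x_\beta(v/(\lambda^2-1))\big).$$
Hence $\rho$ is given by a $k$-morphism on each root group. Each $\beta^\vee(v)$ is a product of root elements with entries $\pm v^{\pm1}$ and $\pm1$, so $\rho$ is also given by a $k$-morphism on the restriction of scalars of the big cell of $G'$. The $H(k)$-translates of this open subscheme cover $H$. By density of $k$-points, the resulting morphisms glue to a homomorphic section $H\to E$.

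For surjectivity, let $s\in\mathrm{Sym}(\ell,W)$. For each smooth $k$-scheme $X$, the map $X_\ell\to X$ is a homeomorphism. Evaluating the extension of §5.1.1 (ii) on the schemes $X_\ell$ therefore gives a central extension
$$1\to\mathcal K\to\mathcal E\to H\to1$$
of Zariski sheaves on smooth $k$-schemes, where $\mathcal K(X)=\mathcal K_2(X_\ell)$.

By §2.1.1, $\mathcal K$ is the sheafification of the quotient of $X\mapsto T_\ell(X)^{\otimes2}$ by the Steinberg relations. Thus $s$ defines a map $\mathcal K\to W$. The pushout $E$ of $\mathcal E$ along this map is a Zariski $W$-torsor over $H$, so it is represented by a smooth affine $k$-scheme. By the Yoneda lemma, it is a central extension of $k$-groups. The commutator formula of §5.1.1 gives $s_E=s$. ∎

By Proposition 2.2.2, central extensions of $H$ by $W$ are thus classified by the homomorphisms $\prod_i\mathbf K_2(\ell_i/k)\to W$.

### 5.2. The classification

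**Theorem 5.2.1.** *Suppose that $k$ is separably closed and that $p\ge5$. A $k$-group $G$ is simply connected and quasi-semisimple if and only if it is a central extension, as in Proposition 5.1.2, that is classified by a surjection*
$$\prod_i\mathbf K_2(\ell_i/k)\twoheadrightarrow W$$
*onto a wound group. In this case, $W=\mathscr R_u(G)$.*

*Proof.* Let $E$ be a central extension of $H$ by a wound group $W$ as in Proposition 5.1.2. The group $H$ is pseudo-reductive, and the largest reductive quotient of $H_{\overline k}$ is $\prod_i(G'_i)_{\overline k}$ [CGP15, 1.1.10, A.5.11]. Thus $\mathscr R_u(E)=W$, and $E$ is quasi-reductive and simply connected.

Let $W_0\le W$ be the image of $\prod_i\mathbf K_2(\ell_i/k)$. The extension $E$ is pushed out from an extension by $W_0$, so $W/W_0$ is a commutative quotient of $E$. On the other hand, the derived group of $E$ surjects onto $H$, and it contains $W_0$ by the definition of $s_E$. Hence $E$ is perfect if and only if $W_0=W$.

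It remains to show that every simply connected quasi-semisimple $G$ is a central extension of some $H$ as above by $W:=\mathscr R_u(G)$. A perfect, connected, smooth, affine group is generated by its tori, and tori act trivially on wound groups [CGP15, A.2.11, B.4.4]. Thus $W$ is central.

The quotient $G/W$ is pseudo-reductive and perfect. Since $p\ge5$, it is standard [CGP15, Theorem 5.1.1]. It therefore has the form $H/Z$, with $H$ as in Proposition 5.1.2 and $Z\le H$ central [CGP15, §4.1].

The largest reductive quotient of $G_{\overline k}$ is the quotient of $\prod_i(G'_i)_{\overline k}$ by the image of $Z_{\overline k}$, which is central. Since $G$ is simply connected, this image is trivial. Each map $Z_{\ell_i}\to G'_i$ is then trivial, so $Z=1$ by adjunction. ∎

**Corollary 5.2.2.** *Let $k$ be any field of characteristic $p\ge5$, and let $G$ be a simply connected quasi-semisimple $k$-group. Then $G$ satisfies the conditions of Theorem 1.1.2 if and only if it is pseudo-reductive. In particular, if $[k:k^p]\le p$, then every such $G$ is pseudo-reductive.*

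*Proof.* By Theorem 5.2.1, the group $\mathscr R_u(G)_{k^s}$ is generated by symbols. It is therefore trivial if and only if all symbols with values in it are trivial. The first claim follows from Theorem 4.2.2, and the second from Corollary 4.2.3. ∎
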